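\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\begin{document}
\title{The Dimension of Quantum Fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The stationary distribution of a repeatedly measured two-level system is shown to have dimension equal to the entropy of the jump maps divided by their Lyapunov exponent, whenever this ratio does not exceed the dimension of the ambient space. No separation or Diophantine condition is imposed. The proof covers constant probabilities as well as the Born rule, and so it also removes the Diophantine hypothesis from the known dimension formulas for Furstenberg measures on the real and complex projective lines. As an application we relate the dimension of the tetrahedral quantum fractal to the quantum characteristic exponent and locate the transition to full dimension.
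\end{abstract}

\noindent
{\bf 1. Introduction}\\[4mm]
A quantum system watched by a measuring device performs a random walk on its space of pure states. When the measured observables do not commute, the walk never settles down, and its long time statistics is often described by a fractal measure. In classical dynamics the dimension of an invariant measure is expressed through entropy and Lyapunov exponents. It is natural to ask for such a formula for quantum jumps.

The question was raised by Blanchard, Jadczyk and Olkiewicz [1]. For a simultaneous unsharp measurement of four spin components they computed the exponent $\lambda_q$ with which the averaged state forgets its initial value. Guided by numerical estimates, they suggested that $\lambda_q$ is related to the Hausdorff dimension of the fractal drawn by a sample path. Quantum iterated function systems were studied further in [2,3], and uniqueness of the invariant measure was proved by Benoist, Fraas, Pautrat and Pellegrini [4]; see also [5]. The dimension is harder to obtain. The jump maps are not contractions, their images overlap, and their probabilities depend on the state.

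For constant probabilities the invariant measure is the Furstenberg measure of a product of random matrices [6]. Ledrappier [7] expressed its dimension by the entropy of the random walk when the matrices generate a discrete group. Building on Hochman's work on self-similar measures [8], Hochman and Solomyak [9] for $SL(2,{\bf R})$, and Rapaport and Ren [10] for $SL(2,{\bf C})$, replaced discreteness by a Diophantine condition: distinct products of length $n$ must be at least exponentially far apart. Rapaport and Ren expected this condition to be superfluous and left its removal open. State dependent probabilities on the line have been treated for typical parameters under a transversality assumption, see [11].

For similarities of the line the separation condition was recently removed by OpenAI [12] and by Kittle and Kogler [13], and Rapaport [14] extended the method to diagonal affine maps. These proofs use the fact that a sum of many independent copies of a random translation takes few values. As stressed in [13], this depends on commutativity, and so it is not available for products of spin matrices.

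In this paper we prove the dimension formula for M\"obius maps without any separation condition, both for the Born rule and for constant probabilities. From [12,13] we take the general plan of showing that entropy hidden at arbitrarily small scales must leave a trace in the measure. The use of two-point perturbations goes back to Varj\'u [15]. The new ingredient is that noncommutativity takes over the role of the estimate for sums. If two products are very close, their quotient is conjugated in exponentially many different ways by the outcomes which precede them. This allows one to tell the two products apart with an exponentially small rate of false alarms, however close they are. It follows that any $M$ distinct nearby products can transmit an amount of information of order $\log M$, and this excludes a drop of dimension. At the end we return to the measurement of [1].\\[4mm]
{\bf 2. Invariant measures}\\[4mm]
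We identify the pure states of a two-level system with the sphere $S^2={\bf C}P^1$ and represent them by unit vectors. The distance $d(x,y)=|\det(x,y)|$ is half of the chordal one. A matrix $g\in SL(2,{\bf C})$, taken up to sign, acts on $S^2$. We write $gx$ for the image of a state and $\|gx\|$ for the length of the image vector. Let $x^-(g)$ be the direction most contracted by the matrix $g$, and let $x^+(g)=x^-(g^{-1})$. The singular value decomposition gives
\[
\begin{gathered}
d(gx,gy)=\frac{d(x,y)}{\|gx\|\,\|gy\|},\qquad
\|g\|\,d(x,x^-(g))\le\|gx\|\le\|g\|,\\
d(gx,x^+(g))\le\|gx\|^{-2}.
\end{gathered}\tag{1}
\]
Fix $g_1,\dots,g_N\in SL(2,{\bf C})$. The state $x$ jumps to $g_ix$ with probability
\[
p_i(x)=b_i\|g_ix\|^\beta,\qquad b_i>0,\qquad \sum_ip_i(x)=1,\qquad \beta\in\{0,2\}.\tag{2}
\]
For $\beta=2$ this is the Born rule for arbitrary invertible Kraus operators $\sqrt{b_i}\,g_i$. For $\beta=0$ the probabilities are constant. We always assume that\\[1mm]
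(A) {\it the semigroup $\Gamma$ generated by the $g_i$ is unbounded and has no finite orbit on $S^2$.}\\[1mm]
Let $\bG$ be the real Zariski closure of $\Gamma$ in $PSL(2,{\bf C})$ and $\mathfrak g$ its Lie algebra. By (A), $\mathfrak g$ is neither solvable nor compact. Hence either $\mathfrak g=sl(2,{\bf C})$, and we put $\Sigma=S^2$, or $\mathfrak g$ is conjugate to $sl(2,{\bf R})$ and $\bG$ preserves a circle $\Sigma$. Let $D=\dim\Sigma$. In both cases the vector fields of $\mathfrak g$ span every tangent space of $\Sigma$. Since $\mathfrak g$ is simple, $\Gamma$ acts on it irreducibly over ${\bf R}$.

There is exactly one probability measure satisfying $\nu=\sum_ig_i(p_i\nu)$. For $\beta=0$ this is Furstenberg's theorem [6,16]. For $\beta=2$ it follows from [4, Theorem 1.1], whose hypotheses hold in dimension two when the Kraus operators have no common eigenvector and are not all multiples of unitaries. The measure $\nu$ is carried by $\Sigma$, and its support is infinite by (A). Let $\nu_g$ be the probability measure proportional to $\|gx\|^\beta\nu(dx)$. Since $\nu$ is not a point mass, (1) gives a constant $C_0$ such that
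\[
C_0^{-1}\|g\|^\beta\le\int\|gx\|^\beta d\nu\le\|g\|^\beta,\qquad
d(x,x^-(g))^2\le\frac{d\nu_g}{d\nu}(x)\le C_0.\tag{3}
\]
Below, $c$ and $C$ are positive constants which depend only on the system and may change from line to line.

Consider the stationary process, which is ergodic by the uniqueness of $\nu$. We number it backwards in time. Thus $X_0$ is the present state, $\omega_1,\omega_2,\dots$ are the past outcomes, and $X_{k-1}=g_{\omega_k}X_k$. For a word $w=i_1\dots i_n$ put $g_w=g_{i_1}\cdots g_{i_n}$ and $b_w=b_{i_1}\cdots b_{i_n}$. With $W_n=\omega_1\dots\omega_n$ and $G_n=g_{W_n}$ we have
\[
\Prob(W_n=w,\ X_n\in dx)=b_w\|g_wx\|^\beta\nu(dx).\tag{4}
\]
We write $P(w)=\Prob(W_n=w)$. Given $W_n=w$, the state $X_n$ has the law $\nu_{g_w}$. The {\bf Lyapunov exponent} and the {\bf entropy of the jump maps} are
\[
\chi=\E\log\|g_{\omega_1}X_1\|^2,\qquad h_\Gamma=\lim_{n\to\infty}\frac1nH(G_n),
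\]
where $H$ is the Shannon entropy and the limit exists by subadditivity. For $\beta=0$ we have $\chi>0$ by [6,16]. For $\beta=2$ Jensen's inequality gives $\chi=\int\sum_ip_i\log(p_i/b_i)\,d\nu\ge-\log\sum_ib_i$. This is positive because $\sum_ib_i\,{\rm tr}\,g_i^*g_i=2$, while ${\rm tr}\,g^*g>2$ for nonunitary $g$. Put $S_n=\log\|G_nX_n\|^2$. By the ergodic theorem and (1), almost surely
\[
S_n/n\to\chi,\qquad d(X_0,x^+(G_n))\le e^{-S_n}.\tag{5}
\]
We denote mutual information by $I(\cdot\,;\cdot)$ and relative entropy by $H(P|Q)$. Restricting $P$ and $Q$ to an event $E$ and its complement, one gets
\[
H(P|Q)\ge P(E)\log\frac1{Q(E)}-\log2.\tag{6}
\]
The next statement adapts the argument of Feng and Hu [17] to our setting.\\[2mm]
{\bf Proposition 2.1}. {\it The measure $\nu$ has no atoms. It is exact dimensional, that is, $\log\nu(B(x,r))/\log r$ tends to a constant $\delta=\dim\nu$ for $\nu$-almost all $x$ as $r\to0$. Moreover $\delta>0$ and}
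\[
n\delta\chi\le I(W_n;X_0)=I(G_n;X_0)\le n\delta\chi+\log C_0.\tag{7}
\]
{\bf Proof}: By (5), $X_0$ is a function of the outcomes. If $y$ were an atom, L\'evy's zero-one law would give $\nu_{G_n}(\{G_n^{-1}y\})=\Prob(X_0=y\,|\,W_n)\to1$ with positive probability. But there are three disjoint closed balls of positive measure, and by (3) every $\nu_g$ gives mass at least $c$ to two of them. So there are no atoms.

The densities $\phi_i=d(g_i\nu)/d\nu$ exist and are bounded, because the $p_i$ are bounded below. Put $h_F=\E\log\phi_{\omega_1}(X_0)$. Given $W_n$, the state $X_0$ has the law $G_n\nu_{G_n}$, which depends only on $G_n$. The chain rule for densities gives
\[
I(W_n;X_0)=I(G_n;X_0)=nh_F+\E\log\frac{d\nu_{G_n}}{d\nu}(X_n).
\]
The last term is an average of relative entropies and lies in $[0,\log C_0]$. By (5), (6) and the absence of atoms, $I(G_n;X_0)\to\infty$. Hence $h_F>0$, and it remains to show that the local dimension equals $h_F/\chi$.

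Let $\phi_{i,r}(x)=g_i\nu(B(x,r))/\nu(B(x,r))$. By the differentiation and covering theorems of Besicovitch [18], $\phi_{i,r}\to\phi_i$ almost everywhere and $g_i\nu\{\inf_r\phi_{i,r}<t\}\le Ct$. Dominated convergence yields
\[
\lim_{\rho\to0}\E\sup_{r\le\rho}\big|\log\phi_{\omega_1,r}(X_0)-\log\phi_{\omega_1}(X_0)\big|=0.
\]
Fix $\varepsilon>0$ and put $r_k^\pm=\exp(S_k\pm\varepsilon k-(\chi+3\varepsilon)n)$ for $0\le k\le n$. Almost surely, for large $n$, all these radii are at most $e^{-\varepsilon n}$, and $r_n^-\ge e^{-5\varepsilon n}$. By (1) we then have
\[
B(X_k,r_k^-)\subset g_{\omega_k}^{-1}B(X_{k-1},r_{k-1}^-),\qquad
g_{\omega_k}^{-1}B(X_{k-1},r_{k-1}^+)\subset B(X_k,r_k^+).
\]
Taking measures, multiplying over $k$ and using the ergodic theorem we obtain
\[
e^{-nh_F-o(n)}\,\nu(B(X_n,e^{-5\varepsilon n}))\le\nu(B(X_0,e^{-(\chi+3\varepsilon)n}))\le e^{-nh_F+o(n)}.
\]
Since $\nu\{x:\nu(B(x,r))\le r^3\}\le Cr$, the Borel--Cantelli lemma shows that the measure on the left is eventually at least $e^{-15\varepsilon n}$. Now let $\varepsilon\to0$. $\Box$\\[2mm]
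Our main result identifies the number $\delta$.\\[2mm]
{\bf Theorem 2.2}. {\it Assume (A) and let $\beta\in\{0,2\}$. Then}
\[
\dim\nu=\min\Big\{D,\ \frac{h_\Gamma}{\chi}\Big\}.\tag{8}
\]
For $\beta=0$ this is the conclusion of [9] and [10] without their Diophantine hypotheses. The upper bound in (8) follows from (7), because $I(G_n;X_0)\le H(G_n)$. The next two sections prove the lower bound, and in both we assume that $\delta<D$.\\[4mm]
{\bf 3. Small perturbations of the invariant measure}\\[4mm]
Let $\varrho$ be the left invariant length metric on $PSL(2,{\bf C})$ defined by the operator norm on the Lie algebra, and let $|u|=\varrho(u,1)$. Then
\[
d(ux,x)\le|u|,\qquad \|u\|\le e^{|u|},\qquad |g^{-1}ug|\le\|g\|^2|u|.\tag{9}
\]
Near the identity the exponential map, and the action of each element on $S^2$, change distances by a factor of at most $2$. For $r\le R\le1$, a set of diameter at most $R$ in the group can be split into at most $C(R/r)^6$ pieces of diameter at most $r$. We put $L=\max_i\log\|g_i\|^2$ and write $E^r$ for the $r$-neighborhood of a set $E\subset S^2$. Measures are compared at resolution $r$ by
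\[
\|\mu-\mu'\|_r=\sup\Big\{\Big|\int f\,d\mu-\int f\,d\mu'\Big|:\ |f|\le1,\ {\rm Lip}(f)\le1/r\Big\}.
\]
We first show that a small displacement of $\nu$ is visible at its own scale. The transfer between scales by a stopping time is modeled on the nonsaturation lemma of [12], which has a predecessor in [19].\\[2mm]
{\bf Lemma 3.1}. {\it For all sufficiently small $\tau>0$ and all distinct $t,t'\in\bG$ with $|t|,|t'|\le\tau$ we have $\|t\nu-t'\nu\|_{\varrho(t,t')}\ge8\tau$.}\\
{\bf Proof}: Put $\sigma=(D-\delta)/2$. We begin by constructing, for every integer $R\ge2$ and every $r>0$, a set $F$ with $\nu(F)\ge c$ such that\\[1mm]
($*$) every subset of $F$ of diameter at most $Rr$ is covered by $CR^{D-\sigma}$ balls of radius $r$.\\[1mm]
Here $c$ and $C$ do not depend on $R$ and $r$. For $\rho=R^{-l}$ let
\[
E=\{x\in{\rm supp}\,\nu:\ \nu(B(x,R\rho))\le R^{D-\sigma}\nu(B(x,\rho))\}.
\]
By exact dimensionality, almost every $x$ belongs to $E$ for a set of indices $l$ of lower density at least $2c'=1-\delta/(D-\sigma)>0$. So we can choose $\rho<r$ with $\nu(E)\ge c'$. Suppose $A\subset E$ has diameter at most $R\rho/2$. Each ball $B(x,\rho)$ with $x\in A$ lies in $A^\rho$ and has measure at least $R^{\sigma-D}\nu(A^\rho)$. At most $R^{D-\sigma}$ such balls are disjoint, so $A$ is covered by $R^{D-\sigma}$ balls of radius $2\rho$.

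Stop at the first $n$ with $\|G_n\|^2\ge r/\rho$. This represents $\nu$ as a mixture of measures $g\nu_g$ with $r/\rho\le\|g\|^2\le e^Lr/\rho$. By (3), one of these $g$ satisfies $\nu(g^{-1}E)\ge c'/C_0$. Choose $\eta$ so that all balls of radius $\eta$ have measure at most $c'/(2C_0)$, and put $F=g^{-1}E\setminus B(x^-(g),\eta)$. By (1), $g$ multiplies distances in $F$ by factors between $e^{-L}\rho/r$ and $\eta^{-2}\rho/r$. This gives ($*$).

It is enough to prove that $\liminf\|u\nu-\nu\|_{|u|}>0$ as $u\to1$ in $\bG\setminus\{1\}$, since we may then take $u=t^{-1}t'$. Suppose the contrary. Passing to a subsequence, we find $r_j\to0$ such that
\[
V=\{\xi\in\mathfrak g:\ \|e^{r_j\xi}\nu-\nu\|_{r_j}\to0\}
\]
contains a nonzero element. The set $V$ is closed under addition, because $e^{r\xi}e^{r\xi'}$ and $e^{r(\xi+\xi')}$ are at distance $O(r^2)$. If $\xi\in V$ and $\phi\in L^1(\nu)$, then $\|e^{r_j\xi}(\phi\nu)-\phi\nu\|_{r_j}\to0$. For Lipschitz $\phi$ this follows by using $f\phi$ as a test function, and for general $\phi$ by approximation. Taking $\phi=\phi_i$, so that $\phi\nu=g_i\nu$, and applying $g_i^{-1}$, we get $g_i^{-1}\xi g_i\in V$. By irreducibility $V$ contains a basis $\xi_1,\dots,\xi_p$ of $\mathfrak g$.

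Fix $R$. Take $F$ as above with $r=r_j$, and let $f(x)=\max\{0,1-d(x,F)/r_j\}$. For ${\bf k}\in\{1,\dots,R\}^p$ put $u_{\bf k}=\exp(r_j\sum_lk_l\xi_l)$. By the definition of $V$,
\[
\int f(u_{\bf k}x)\,d\nu\ge c-o(1)\qquad(j\to\infty).
\]
On the other hand, for $x\in\Sigma$ we have $u_{\bf k}x=x+r_j\sum_lk_l\xi_l(x)+O(R^2r_j^2)$ in normal coordinates, and the vectors $\xi_l(x)$ span the tangent space uniformly in $x$. Hence, for large $j$, a ball of radius $2r_j$ contains $u_{\bf k}x$ for at most $CR^{p-D}$ values of ${\bf k}$. All these points lie within $CRr_j$ of $x$. So, by ($*$), $f(u_{\bf k}x)>0$ for at most $CR^{p-\sigma}$ values of ${\bf k}$. Averaging over ${\bf k}$ gives $c\le CR^{-\sigma}$, which is false for large $R$. $\Box$\\[2mm]
We fix such a $\tau<1/2$, small enough for the estimates near the identity stated above. A {\bf tree} of depth $0$ is a single element of $\bG$. A tree of depth $k$ is the union of two trees of depth $k-1$ which lie at a positive distance and whose diameters are at most $\tau$ times that distance. A set is $\rho$-separated if its points are at mutual distances at least $\rho$. Along a tree the small effect of Lemma 3.1 accumulates.\\[2mm]
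{\bf Lemma 3.2}. {\it Let $\cT$ be a $\rho$-separated tree of depth $k\ge1$ within distance $\tau$ of the identity. Then there are $t\in\cT$ and a Borel set $E$ such that}
\[
t\nu(E)\ge\tau/4,\qquad \nu(E^{\rho/k})\le e^{1-k\tau^2/8}.
\]
{\bf Proof}: Consider a branching into subtrees $\cT_+$ and $\cT_-$. Pick $t_\pm\in\cT_\pm$ and put $r=\varrho(t_+,t_-)$. Lemma 3.1 provides a test function, and after centering and halving it we obtain $f$ with $|f|\le1$, ${\rm Lip}(f)\le1/(2r)$ and $\pm\int f\,d(t_\pm\nu)\ge2\tau$. For $t\in\cT_\pm$ we have $d(tx,t_\pm x)\le2\tau r$, and so $\pm\int f\,d(t\nu)\ge\tau$.

For $t\in\cT$ let $\Phi_t$ be the product of the $k$ factors $1\pm\tau f/2$ belonging to the branchings above $t$, with the signs of the subtrees which contain $t$. By induction $2^{-k}\sum_t\Phi_t=1$ everywhere, so $\int\Phi_t\,d\nu\le1$ for some $t$. Since $z-z^2\le\log(1+z)\le z$ for $|z|\le1/2$,
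\[
\int\log\Phi_t\,d(t\nu)\ge k\tau^2/4,\qquad \log\Phi_t\le k\tau/2.
\]
Therefore $E=\{\log\Phi_t\ge k\tau^2/8\}$ satisfies $t\nu(E)\ge\tau/4$. As ${\rm Lip}(\log\Phi_t)\le k/\rho$, the second estimate follows from Markov's inequality. $\Box$\\[2mm]
{\bf Lemma 3.3}. {\it There is $C_1$ such that a $\rho$-separated subset of $\bG$ of diameter less than $2^l\rho\le1$, which contains no tree of depth $k$, has at most $(1+C_1z)^lz^{-k}$ elements for every $z\in(0,1]$.}\\
{\bf Proof}: Let $M(l,k)$ be the largest possible number of elements. Then $M(0,k)\le1$ and $M(l,0)=0$. For $l,k\ge1$ put $R=2^l\rho$ and split the set into at most $C_1$ pieces of diameter at most $\tau R/8$. Two pieces containing trees of depth $k-1$ are less than $R/8$ apart, for otherwise these trees would form a tree of depth $k$. So the union of all such pieces has diameter less than $R/2$. Hence $M(l,k)\le M(l-1,k)+C_1M(l-1,k-1)$, and the bound follows by induction. $\Box$\\[2mm]
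The next lemma has no counterpart for commuting translations.\\[2mm]
{\bf Lemma 3.4}. {\it There is $c_1>0$ with the following property. Let $\varepsilon>0$ and let $m$ be large in terms of $\varepsilon$. If $\xi\in sl(2,{\bf C})$, $\|\xi\|=1$, and $\mathcal B$ is a set of words of length $m$ with $P(\mathcal B)\ge\varepsilon$, then at least $e^{c_1m}$ of the matrices $\xi_s=g_s^{-1}\xi g_s$, $s\in\mathcal B$, are at mutual distances greater than $1$.}\\
{\bf Proof}: We have $\|\xi_{W_m}\|\ge|\det(X_m,\xi_{W_m}X_m)|=e^{S_m}|\det(X_0,\xi X_0)|$. The quadratic form $\det(x,\xi x)$ factorizes, so its modulus is at least $c\,d(x,y_1)d(x,y_2)$ for some $y_1,y_2$. Since $\nu$ has no atoms, the probability that $\|\xi_{W_m}\|\ge e^{\chi m/2}$ tends to one uniformly in $\xi$. We discard the other words from $\mathcal B$, keeping $P(\mathcal B)\ge\varepsilon/2$.

Put $y_s=x^-(g_s)$. Then $\|\xi_sy_s\|\le1$. If $\|\xi_s-\xi_{s'}\|\le1$, then also $\|\xi_sy_{s'}\|\le2$, and Cramer's rule gives $\|\xi_s\|\,d(y_s,y_{s'})\le3$. Thus, if a maximal family at mutual distances greater than $1$ has $M$ elements, the points $y_s$, $s\in\mathcal B$, are covered by $M$ balls of radius $3e^{-\chi m/2}$.

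To bound $M$ we reverse time. For $\beta=0$ let $Q=1$. For $\beta=2$ choose an invertible matrix $Q$ with $\|Qy\|^2=\int|\det(y,x)|^2d\nu(x)$ for $y\in{\bf C}^2$. The invariance of $\nu$ gives $\sum_ib_i\|Qg_i^{-1}y\|^2=\|Qy\|^2$. So in both cases the matrices $\check g_i=Qg_i^{-1}Q^{-1}$, with the same $b_i$ and $\beta$, satisfy (2) and (A). We mark the objects of this system by a check. The reversed word $\check s$ has the product $Qg_s^{-1}Q^{-1}$, and $\check P(\check s)\ge cP(s)$ by (3) and (4). If $\check W_m=\check s$, then $Q^{-1}\check X_0=g_s^{-1}Q^{-1}\check X_m$, and (1) gives $d(Q^{-1}\check X_0,y_s)\le Ce^{-\check S_m}$.

Put $a=\min\{\chi,\check\chi\}/2$. For large $m$ it follows that $M$ balls of radius $Ce^{-am}$ carry $\check\nu$-measure at least $c\varepsilon$. By Proposition 2.1, $\check\nu$ is exact dimensional with $\check\delta>0$. Hence $M\ge e^{a\check\delta m/2}$ for large $m$. $\Box$\\[2mm]
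We now combine the four lemmas into a statistical test. For $g\in\Gamma$ let $P_g^m$ be the conditional law, given $G_n=g$, of the pair $(s,X_0)$ with $s=\omega_{n+1}\dots\omega_{n+m}$. By (3) and (4) it does not depend on $n$, the word $s$ has probability at most $C_0^2P(s)$, and given $s$ we have $X_0=gg_sX'$ with $X'$ distributed according to $\nu_{gg_s}$. Put $K=L+1$.\\[2mm]
{\bf Proposition 3.5}. {\it There are $\theta,c_2,m_0>0$ with the following property. Let $m\ge m_0$, and let $\gamma_0,\gamma_1\in\Gamma$ satisfy $0<r=\varrho(\gamma_0,\gamma_1)\le e^{-Km}$. Then there is an event $\cE$ such that, for $g\in\Gamma$,}
\[
\begin{aligned}
P_g^m(\cE)&\ge\theta&&\text{\it if }\ \varrho(g,\gamma_1)\le re^{-Km},\\
P_g^m(\cE)&\le e^{-c_2m}&&\text{\it if }\ \varrho(g,\gamma_0)\le re^{-Km}.
\end{aligned}
\]
{\bf Proof}: Write $\gamma_0^{-1}\gamma_1=e^{r'\xi}$ with $\|\xi\|=1$ and $r/2\le r'\le2r$. For words $s$ of length $m$ put $t_s=g_s^{-1}\gamma_0^{-1}\gamma_1g_s=e^{r'\xi_s}$. Then $|t_s|\le e^{Lm}r\le e^{-m}$. Let $k=\lfloor c'm\rfloor$, with $c'\in(0,1)$ chosen below. Call $s$ good if there is a set $E_s$ with
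\[
t_s\nu(E_s)\ge\tau/4,\qquad \nu(E_s^{r/(4m)})\le e^{1-k\tau^2/8}.
\]
Suppose that the other words have $P$-measure at least $1/(2C_0^2)$. By Lemma 3.4 their elements $t_s$ include an $(r/4)$-separated set of size $e^{c_1m}$. Its diameter is at most $2e^{Lm}r$, so Lemma 3.3 applies with $l\le Cm$. Choose $z$ so small that $(1+C_1z)^l\le e^{c_1m/3}$, and then $c'$ so small that $z^{-k}\le e^{c_1m/3}$. The set must then contain a tree of depth $k$, and by Lemma 3.2 one of its elements comes from a good word. This is a contradiction. Hence, under every $P_g^m$, the word $s$ is good with probability at least $1/2$.

Define
\[
\cE=\{(s,x):\ s\text{ is good and }g_s^{-1}\gamma_0^{-1}x\in E_s^{r/(8m)}\}.
\]
Let $|v|\le re^{-Km}$ and $v_s=g_s^{-1}vg_s$. By (9), $|v_s|\le re^{-m}<r/(16m)$ for large $m$. If $g=\gamma_1v$, then $g_s^{-1}\gamma_0^{-1}X_0=t_sv_sX'$, so $\cE$ occurs whenever $s$ is good and $t_sX'\in E_s$. By (3) and the absence of atoms, a set of $\nu$-measure at least $\tau/4$ has $\nu_{gg_s}$-measure bounded below by a constant $2\theta>0$. This proves the first estimate. If $g=\gamma_0v$, then $g_s^{-1}\gamma_0^{-1}X_0=v_sX'$, so $\cE$ implies $X'\in E_s^{r/(4m)}$. By (3) this has probability at most $C_0e^{1-k\tau^2/8}$, which proves the second. $\Box$\\[4mm]
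{\bf 4. Information carried by close products}\\[4mm]
We regard $g\mapsto P_g^q$ as a noisy channel. For a finite nonempty set $\cS\subset\Gamma$ its {\bf capacity} $\cC_q(\cS)$ is the maximum of $I(G;O)$ over all laws of $G$ on $\cS$, where the output $O$ has the conditional law $P_G^q$. For $m\le q$ the events of Proposition 3.5 can be read from $O$ by ignoring all but the first $m$ letters of $s$.

The following bound does not involve the smallest distance in $\cS$. Its proof extracts separated clusters recursively, in the spirit of metric Ramsey theory [20]; the choice of the first ball is a device from [21].\\[2mm]
{\bf Proposition 4.1}. {\it There are $c_3,\varepsilon_0>0$ such that, for all large integers $q$, every nonempty $\cS\subset\Gamma$ with at most $e^q$ elements and diameter at most $e^{-Kq}$ satisfies}
\[
\cC_q(\cS)\ge c_3\log(\varepsilon_0|\cS|).
\]
{\bf Proof}: We use induction on $M=|\cS|$. There is nothing to prove if $\varepsilon_0M\le1$. Suppose that $\cS_1,\dots,\cS_{k'}$ are disjoint nonempty subsets of $\cS$, with $k'\ge2$. Choose an index $J$ uniformly, and then choose $G$ from an optimal law on $\cS_J$. The chain rule gives
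\[
\cC_q(\cS)\ge I(J;O)+\min_l\cC_q(\cS_l).\tag{10}
\]
Let $r_0$ be the least radius for which some closed ball $B(\gamma,r_0)$, $\gamma\in\cS$, contains at least $\varepsilon_0M$ points of $\cS$. Then $r_0>0$. The set $\cS\cap B(\gamma,4r_0)$ splits into at most $C$ pieces of diameter at most $r_0/2$, each with fewer than $\varepsilon_0M$ points. Taking $\varepsilon_0=1/(2C)$, we find that at least $M/2$ points lie in the shells
\[
A_j=\{g\in\cS:\ 2^jr_0<\varrho(g,\gamma)\le2^{j+1}r_0\},\qquad j\ge2.
\]
Since $\sum_k1/(4k^2)<1/2$, there is $k$, $1\le k\le M$, such that $k$ of the shells have at least $M/(4k^2)$ points each. Let $k_0$ be a large constant.

Suppose first that $k\ge k_0$, and put $m=\lceil\log k\rceil\le q$. Among these shells select $k'=\lceil\sqrt k\,\rceil$ whose indices differ by at least $2Km+1$, and number them from the inside out. In the $l$-th one, say $A_j$, choose a subset $\cS_l$ of diameter at most $e^{-Km}2^jr_0$ with
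\[
|\cS_l|\ge cMk^{-2}e^{-6Km}\ge Mk^{-6K-3}.
\]
The sets $\cS_1,\dots,\cS_{l-1}$ lie within $e^{-Km}2^jr_0$ of $\gamma$. Let $P_l$ be the law of $O$ given $J=l$, and let $\bar P_l=(P_1+\dots+P_l)/l$. Proposition 3.5, with $\gamma_0=\gamma$ and $\gamma_1\in\cS_l$, gives events $\cE_l$ such that
\[
P_l(\cE_l)\ge\theta,\qquad \bar P_l(\cE_l)\le1/l+k^{-c_2}.
\]
We reveal $J$ by asking in turn whether $J=k'$, whether $J=k'-1$, and so on. The chain rule, followed by (6) for the terms with $l\ge k'/2$, gives
\[
\begin{aligned}
I(J;O)&=\sum_l\frac l{k'}\,I({\bf 1}_{J=l};O\,|\,J\le l)\ \ge\ \frac1{k'}\sum_lH(P_l|\bar P_l)\\
&\ge\frac12\Big(\theta\log\frac1{2/k'+k^{-c_2}}-\log2\Big)\ \ge\ c'\log k,
\end{aligned}
\]
where $c'>0$ is a constant. By (10) the induction closes if $(6K+3)c_3\le c'$.

Suppose now that $k<k_0$. One shell $A_j$ has at least $M/(4k_0^2)$ points, and its distance from $B(\gamma,r_0)$ is at least $2^{j-1}r_0$. Fix $m\ge m_0$ with $e^{-c_2m}\le\theta/2$. Choose $\cS_1\subset\cS\cap B(\gamma,r_0)$ and $\cS_2\subset A_j$ of diameters at most $e^{-Km}2^{j-1}r_0$, each with at least $c''M$ points, where $c''>0$ is a constant. By Proposition 3.5 some event has probability at most $\theta/2$ when $J=1$ and at least $\theta$ when $J=2$. Pinsker's inequality gives $I(J;O)\ge\theta^2/8$. By (10) the induction closes if $c_3\log(1/c'')\le\theta^2/8$. $\Box$\\[2mm]
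{\bf Proof of Theorem 2.2}: Suppose that $\delta<D$ and $\delta\chi<h_\Gamma$. Fix $\eta\in(0,\chi)$ with $(10+6K)\eta\le(h_\Gamma-\delta\chi)/2$. Put $q=\lfloor\eta n\rfloor$ and let $n\to\infty$. A subset of $\Gamma$ with $\lfloor e^q\rfloor$ elements and diameter at most $e^{-Kq}$ will be called a cluster.

We decompose the law of $G_n$ as follows. As long as the support of the remaining measure contains a cluster, we subtract the largest possible multiple of a law which attains the capacity of that cluster. Each step removes a point from the support, so the procedure ends. Let $\lambda$ be the total mass subtracted, and let $\mathcal R$ be the support of the remainder. Then $\Prob(G_n\in\mathcal R)\ge1-\lambda$, and $\mathcal R$ contains no cluster.

We first show that $\lambda$ stays away from zero. By (1), (3), (5) and the absence of atoms, $n^{-1}\log\|G_n\|^2\to\chi$ in probability. By exact dimensionality and (5), there are at most $e^{(\delta\chi+\eta)n}$ balls of radius $2e^{-(\chi-\eta)n}$ whose union contains $x^+(G_n)$ with probability tending to one. Let $\mathcal G_n$ be the set of all $g$ with $x^+(g)$ in this union and $|\log\|g\|^2-\chi n|\le\eta n$. If $g,g'\in\mathcal G_n$ belong to the same ball, the singular value decomposition gives
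\[
\|g^{-1}g'\|\le\|g\|\|g'\|\,d(x^+(g),x^+(g'))+\frac{\|g\|}{\|g'\|}+\frac{\|g'\|}{\|g\|}+1\le7e^{2\eta n}.
\]
The set $\{\|u\|\le R\}$ has Haar measure $O(R^4)$, so it is covered by $O(R^4r^{-6})$ sets of diameter $r\le1$. Hence $\mathcal G_n$ is covered by $O(e^{(\delta\chi+(9+6K)\eta)n})$ sets of diameter $e^{-Kq}$. Each of them contains fewer than $e^q$ points of $\mathcal R$. Distinguishing whether $G_n\in\mathcal R\cap\mathcal G_n$ or not, we get
\[
H(G_n)\le\big(\delta\chi+(10+6K)\eta+\lambda\log N\big)n+o(n).
\]
Therefore $\liminf\lambda\ge(h_\Gamma-\delta\chi)/(2\log N)>0$.

Let $Y$ label the term of the decomposition from which $G_n$ is drawn, and put $Y=G_n$ on the remainder. We take $Y$ to be conditionally independent of the process given $G_n$. With $s=\omega_{n+1}\dots\omega_{n+q}$, Proposition 4.1 gives
\[
I(G_n;s,X_0\,|\,Y)\ge\lambda c_3\log(\varepsilon_0\lfloor e^q\rfloor)\ge cn.\tag{11}
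\]
On the other hand, by the chain rule,
\[
I(G_n;s,X_0\,|\,Y)=I(G_n;s\,|\,Y)+I(G_n,s;X_0)-I(Y,s;X_0).
\]
The first term is at most $I(G_n;s)\le2\log C_0$. By (7) the second is at most $(n+q)\delta\chi+\log C_0$.

To estimate the third, note that $Y$ determines an element $g_Y$ with $\varrho(g_Y,G_n)\le e^{-Kq}$. By (9), $G_{n+q}=g_Yg_sv$ with $|v|\le1$. So, by (1), the point $Z=x^+(g_Yg_s)$, which is a function of $(Y,s)$, satisfies $d(Z,X_0)\le e^{2-S_{n+q}}$. For small $\varepsilon>0$ put $r=e^{-(\chi-\varepsilon)(n+q)}$ and consider the event
\[
d(Z,X_0)\le r,\qquad \nu(B(X_0,2r))\le r^{\delta-\varepsilon}.
\]
Its probability tends to one. If $Z$ and $X_0$ were independent, with the same marginals, its probability would be at most $r^{\delta-\varepsilon}$. Using (6) and letting $\varepsilon\to0$ we obtain $I(Y,s;X_0)\ge(n+q)\delta\chi-o(n)$. Thus the left-hand side of (11) is $o(n)$, a contradiction. $\Box$\\[4mm]
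{\bf 5. Continuous quantum measurements}\\[4mm]
We apply the theorem to the model of [1] with zero Hamiltonian, the case for which the fractals were studied there. The unit vectors $\vec n_1,\dots,\vec n_4$ point to the vertices of a regular tetrahedron, and the detectors are coupled through $a_i=\frac12(1+\alpha\,\vec n_i\cdot\vec\sigma)$, $0<\alpha<1$, with coupling constant $\kappa>0$. The rate of jumps does not depend on the state. The state with Bloch vector $\vec r$ is moved by $a_i$ with probability
\[
p_i(\vec r\,)=\frac{1+v\,\vec r\cdot\vec n_i}4,\qquad v=\frac{2\alpha}{1+\alpha^2}.
\]
The quantum characteristic exponent found in [1] is $\lambda_q=\frac43\kappa\alpha^2$. Here the subscript is part of the symbol. The model is of the form (2) with $\beta=2$, $g_i=2a_i/\sqrt{1-\alpha^2}$ and $b_i=e^{-\ell}$, where
\[
\ell=\log\frac{4(1+\alpha^2)}{1-\alpha^2}=\log\frac{4(4\kappa+3\lambda_q)}{4\kappa-3\lambda_q}.\tag{12}
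\]
Each $g_i$ is hyperbolic with fixed points $\pm\vec n_i$. A finite invariant set would lie in each of these pairs, and an invariant circle would contain all of them. Hence (A) holds and $D=2$. The invariant measure is denoted by $\nu_\alpha$.\\[2mm]
{\bf 5.1} {\it The stationary state}. Let $h=-\int\sum_ip_i\log p_i\,d\nu_\alpha$. By (3) and (4), $H(W_n)=nh+O(1)$, so $h$ is the entropy per click of the measurement record. Put
\[
\psi(t)=-\frac{1+vt}4\log\frac{1+vt}4,\qquad h_\pm=\psi(\pm1)+3\psi(\mp1/3).
\]
We call $\alpha$ {\bf exceptional} if $\epsilon=(1-\alpha)/(1+\alpha)$ is an algebraic number which is a unit at all primes not dividing $6$. Such $\alpha$ form a countable set. A rational $\alpha$ is exceptional only if $\epsilon=2^j3^k$ with $j,k\in{\bf Z}$. In particular the values $0.7$, $0.75$ and $0.95$ used in [1] are not exceptional.\\[2mm]
{\bf Theorem 5.1}. {\it For every $\alpha\in(0,1)$ we have $h_-\le h\le h_+$, $h_\Gamma\le h$ and $\dim\nu_\alpha=\min\{2,\,h_\Gamma/(\ell-h)\}$. If $\alpha$ is not exceptional, then}
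\[
\dim\nu_\alpha=\min\Bigg\{2,\ \frac{h}{\log\dfrac{4(4\kappa+3\lambda_q)}{4\kappa-3\lambda_q}-h}\Bigg\}.\tag{13}
\]
{\bf Proof}: We have $\chi=\int\sum_ip_i\log(p_i/b_i)\,d\nu_\alpha=\ell-h$ and $H(G_n)\le H(W_n)$. So the statements on $h_\Gamma$ follow from Theorem 2.2. To obtain (13) we show that distinct words of equal length give distinct maps, for then $h_\Gamma=h$.

Let $\Pi_i=\frac12(1+\vec n_i\cdot\vec\sigma)$ and $B_i=\Pi_i+\epsilon(1-\Pi_i)=\sqrt\epsilon\,g_i$. In the coordinates of [1] the entries of $\Pi_i$ are algebraic numbers, integral at all primes not dividing $6$. After cancellation a relation takes the form $B_w=\pm B_{w'}$, with different first letters. If $\epsilon$ is transcendental, we may set $\epsilon=0$ in it. If $\epsilon$ has positive valuation at a prime not dividing $6$, we reduce modulo that prime. In both cases each $B_i$ becomes a rank one idempotent $\Pi_i$, over a field in which ${\rm tr}\,\Pi_i\Pi_j=1/3\notin\{0,1\}$ for $i\ne j$. A product of these idempotents is nonzero and has the range of its first factor, and the four ranges are different. So the relation is impossible. For a negative valuation we argue in the same way with $\epsilon^{-1}B_i$ and $1-\Pi_i$.

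The bounds on $h$ follow by Hermite interpolation, as in [22]. The numbers $t_i=\vec r\cdot\vec n_i\in[-1,1]$ satisfy $\sum t_i=0$ and $\sum t_i^2=4/3$. Hence, for a quadratic polynomial $f$, the sum $\sum f(t_i)$ does not depend on $\vec r$. Since $\psi'''>0$, the quadratic which agrees with $\psi$ at $1$ and is tangent to it at $-1/3$ lies above $\psi$ on $[-1,1]$. Comparing with $\vec r=\vec n_1$ we get $\sum\psi(t_i)\le h_+$. The nodes $-1$ and $1/3$ give $\sum\psi(t_i)\ge h_-$. $\Box$\\[2mm]
Formula (13) is a precise form, for the stationary state, of the relation suggested in [1]. The exponent $\lambda_q$ fixes the sum $h+\chi$, and the dimension is the ratio $h/\chi$, cut off at $2$.

The dimension is full when $h_\Gamma=h\ge2\ell/3$ and is less than $2$ when $h<2\ell/3$. The numbers $h_\pm$ decrease with $\alpha$, while $\ell$ increases. At $\alpha=1/2$ the closed formulas give $h_->1.242$ and $h_+<1.293$. Moreover $2\ell/3<1.238$ at $\alpha=0.48$, and $2\ell/3>1.293$ at $\alpha=0.52$. Therefore $\dim\nu_\alpha=2$ for all nonexceptional $\alpha\le0.48$, whereas $\dim\nu_\alpha<2$, and so $\nu_\alpha$ is singular, for all $\alpha\ge0.52$.\\[2mm]
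{\bf 5.2} {\it The limit set}. The closure of a stationary sample path is almost surely $\Lambda={\rm supp}\,\nu_\alpha$. Its dimension may exceed that of the measure. For $\alpha=0.75$, Theorem 5.1 gives $0.75<\dim\nu_\alpha<0.90$, while the numerical value for the limit set quoted in [1] is $1.44$. The case $\beta=0$ of Theorem 2.2 gives access to this set as well. Put
\[
Z_n(t)=\sum_{|w|=n}\|g_w\|^{-2t},\qquad t_0=\sup\Big\{t\ge0:\ \lim_{n\to\infty}\frac1n\log Z_n(t)>0\Big\},
\]
where the limit exists by supermultiplicativity.\\[2mm]
{\bf Theorem 5.2}. {\it If $\alpha$ is not exceptional, then $\dim_H\Lambda\ge\min\{2,t_0\}$. Equality holds if $\|g_w\|\ge ce^{c|w|}$ for some $c>0$ and all words $w$.}\\
{\bf Proof}: For $t<t_0$ choose $n$ with $Z_n(t)\ge1$. Give the maps $g_w$, $|w|=n$, the constant probabilities $b'_w=\|g_w\|^{-2t}/Z_n(t)$. This system contains the $g_i^n$, so it satisfies (A) with $D=2$. It preserves $\Lambda$, which therefore carries its invariant measure. There are no relations, so the entropy of its maps is
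\[
H(b')=\log Z_n(t)+t\sum_wb'_w\log\|g_w\|^2\ge t\chi',
\]
where $\chi'$ is its Lyapunov exponent. Theorem 2.2 gives $\dim_H\Lambda\ge\min\{2,t\}$.

Under the growth condition, $\sum_nZ_n(t)<\infty$ for $t>t_0$. By (1), $d(x^+(g),x^+(gg_i))\le C\|g\|^{-2}$. So $x^+(g_{w_n})$ converges uniformly along the prefixes $w_n$ of infinite words. The limits form a compact set, which contains $\Lambda$ by (5). For each infinite word $e^{cn}\|g_{w_n}\|^{-2}\to0$, so for infinitely many $n$ this quantity is not exceeded by any later term. For such $n$ the limit lies within $C\|g_{w_n}\|^{-2}$ of $x^+(g_{w_n})$. Thus every point of $\Lambda$ belongs to infinitely many of the balls $B(x^+(g_w),C\|g_w\|^{-2})$, and $\dim_H\Lambda\le t$ for all $t>t_0$. $\Box$\\[2mm]
We have not decided whether equality in Theorem 5.2 holds without the growth condition, nor whether $\nu_\alpha$ is absolutely continuous when its dimension is $2$. A nonzero Hamiltonian acting during the random waiting times produces a continuum of jump maps and is not covered by Theorem 2.2.\\[4mm]
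{\bf References}\\[4mm]
$[1]$ Blanchard Ph., Jadczyk A., Olkiewicz R., Completely mixing quantum open systems and quantum fractals, Physica D {\bf 148} (2001) 227-241\\
$[2]$ Jadczyk A., On quantum iterated function systems, arXiv:nlin/0312021\\
$[3]$ {\L}ozi\'nski A., \.Zyczkowski K., S{\l}omczy\'nski W., Quantum iterated function systems, Phys. Rev. E {\bf 68} (2003) 046110\\
$[4]$ Benoist T., Fraas M., Pautrat Y., Pellegrini C., Invariant measure for quantum trajectories, Probab. Theory Relat. Fields {\bf 174} (2019) 307-334\\
$[5]$ Guivarc'h Y., Le Page \'E., Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 52} (2016) 503-574\\
$[6]$ Furstenberg H., Noncommuting random products, Trans. Amer. Math. Soc. {\bf 108} (1963) 377-428\\
$[7]$ Ledrappier F., Une relation entre entropie, dimension et exposant pour certaines marches al\'eatoires, C. R. Acad. Sci. Paris {\bf 296} (1983) 369-372\\
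$[8]$ Hochman M., On self-similar sets with overlaps and inverse theorems for entropy, Ann. of Math. {\bf 180} (2014) 773-822\\
$[9]$ Hochman M., Solomyak B., On the dimension of Furstenberg measure for $SL_2({\bf R})$ random matrix products, Invent. Math. {\bf 210} (2017) 815-875\\
$[10]$ Rapaport A., Ren H., Dimension of Furstenberg measures on ${\bf CP}^1$, arXiv:2511.00729\\
$[11]$ B\'ar\'any B., Simon K., Solomyak B., \'Spiewak A., Typical dimension and absolute continuity for classes of dynamically defined measures, Part II: exposition and extensions, arXiv:2405.06466\\
$[12]$ OpenAI, The entropy-rate dimension formula for self-similar measures on the line, preprint, 24 September 2026, github.com/openai/math, result 148\\
$[13]$ Kittle S., Kogler C., The exact overlaps conjecture for self-similar measures on the real line, arXiv:2610.10511\\
$[14]$ Rapaport A., The exact overlaps conjecture for diagonal self-affine sets, arXiv:2612.02048\\
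$[15]$ Varj\'u P. P., Absolute continuity of Bernoulli convolutions for algebraic parameters, J. Amer. Math. Soc. {\bf 32} (2019) 351-397\\
$[16]$ Benoist Y., Quint J.-F., Random Walks on Reductive Groups, Springer, Cham, 2016\\
$[17]$ Feng D.-J., Hu H., Dimension theory of iterated function systems, Comm. Pure Appl. Math. {\bf 62} (2009) 1435-1500\\
$[18]$ Mattila P., Geometry of Sets and Measures in Euclidean Spaces, Cambridge University Press, Cambridge, 1995\\
$[19]$ Breuillard E., Varj\'u P. P., On the dimension of Bernoulli convolutions, Ann. Probab. {\bf 47} (2019) 2582-2617\\
$[20]$ Bartal Y., Linial N., Mendel M., Naor A., On metric Ramsey-type phenomena, Ann. of Math. {\bf 162} (2005) 643-709\\
$[21]$ Har-Peled S., Mendel M., Fast construction of nets in low-dimensional metrics and their applications, SIAM J. Comput. {\bf 35} (2006) 1148-1184\\
$[22]$ S{\l}omczy\'nski W., Szymusiak A., Highly symmetric POVMs and their informational power, Quantum Inf. Process. {\bf 15} (2016) 565-606
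\end{document}
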